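\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{notations}[remark]{Notations}
\newtheorem{examples}[remark]{Examples}
\theoremstyle{plain}
\newtheorem{theorem}[remark]{Theorem}
\newtheorem{proposition}[remark]{Proposition}
\newtheorem{lemma}[remark]{Lemma}
\newtheorem{corollary}[remark]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[remark]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\NE}{\overline{\mathrm{NE}}}

\begin{document}
\title[Ramified endomorphisms]{Ramified endomorphisms of smooth projective varieties of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

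\subjclass[2020]{Primary 14E20; Secondary 14E30, 14M22, 32H50}
\keywords{surjective endomorphism, rationally connected fibration, foliation, \'etale endomorphism}

\begin{abstract}
We prove that every surjective endomorphism $f$ of a smooth complex projective variety $X$ descends, along a unique smooth morphism $X\to Y$ with rationally connected fibres, to an \'etale endomorphism of $Y$, in such a way that $f$ is int-amplified along the fibres. No iterate, covering or birational modification is needed. The fibration comes from the Harder--Narasimhan filtrations of the iterated pull-backs of the tangent bundle. We study it by combining bend-and-break and the minimal model program with integrality arguments. As a consequence, a primitive endomorphism either is \'etale or has a polarized iterate.
\end{abstract}

\maketitle

\section{Introduction and statement of the result}

The ground field is $\C$. Varieties are irreducible and, unless the context says otherwise, smooth and projective.

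\begin{definition}
A surjective endomorphism $f:X\to X$ is a \emph{nontrivial self-map} if $\deg f\ge2$. It is \emph{polarized} if $f^*L\sim qL$ for an ample divisor $L$ and an integer $q\geq 2$, and \emph{int-amplified} if $f^*L-L$ is ample for an ample divisor $L$. It is \emph{primitive} if no iterate of $f$ descends along a dominant rational map $X\dashrightarrow Z$ with $0<\dim Z<\dim X$.
\end{definition}

Our aim is to describe how an arbitrary surjective endomorphism can ramify, in every dimension.

\begin{theorem}\label{thm:main}
Let $f$ be a surjective endomorphism of a smooth projective variety $X$. There are a smooth morphism $\pi:X\to Y$ onto a smooth projective variety and a surjective endomorphism $g$ of $Y$, with $\pi\circ f=g\circ\pi$, such that
\begin{itemize}
\item[(i)] $g$ is \'etale;
\item[(ii)] the fibres of $\pi$ are rationally connected;
\item[(iii)] $f^*L-L$ is $\pi$-ample for some ample divisor $L$ on $X$.
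\end{itemize}
These properties determine $\pi$. Moreover $f^*$ is diagonalizable on $N^1(X/Y)\otimes\C$, and the modulus of each of its eigenvalues there is a root of an integer $\ge 2$.
\end{theorem}

Thus $Y=X$ exactly when $f$ is \'etale, and $Y$ is a point exactly when $X$ is rationally connected and $f$ is int-amplified. In general $\pi$ is not the maximal rationally connected fibration, since $Y$ may be uniruled. It need not become a product after a finite base change, and the statement fails for normal varieties; see Examples \ref{ex}. Here are two consequences.

\begin{corollary}\label{cor:primitive}
Let $f$ be a primitive nontrivial self-map of $X$. Then either $X$ is rationally connected and an iterate of $f$ is polarized, or $f$ is \'etale. In the second case $X$ has a finite \'etale covering by an abelian variety.
\end{corollary}

\begin{corollary}\label{cor:euler}
Suppose that $\chi(\OO_X)\neq0$, or that the topological Euler characteristic $e(X)$ is not zero, or that $\pi_1(X)$ is finite. Then $g$ is an automorphism. If such an $X$ has a nontrivial self-map, the fibres of $\pi$ have positive dimension.
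\end{corollary}

The last sentence of Corollary \ref{cor:primitive} relies on the recent proof of Campana's abelianity conjecture \cite{OAI}. Nothing else in the paper does.

Surfaces with a nontrivial self-map were classified by Fujimoto \cite{Fuj} and Nakayama \cite{Nak}. Rapagnetta and Sabatino \cite{RS} used that list to find the surfaces with self-maps of every degree. The uniruled surfaces in the list are toric or are $\PP^1$-bundles over a curve, and Theorem \ref{thm:main} gives the corresponding structure in all dimensions.

In higher dimension two classes of maps have been studied systematically. \'Etale self-maps were classified for threefolds of nonnegative Kodaira dimension in \cite{Fuj,FN}, and reduced to simpler ones in \cite{NZ}, assuming the good minimal model conjecture. For polarized and int-amplified maps there is an equivariant minimal model program \cite{MZ18,Meng}; see also \cite{Yos,MaZ}. For a general self-map no such program exists. The closest earlier work is the birational structure theorem of Meng and Zhang for threefolds \cite{MZ23}. Corollary \ref{cor:primitive} proves their ``Dream Building Blocks'' conjecture for primitive self-maps of smooth varieties of any dimension.

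The fibre of $\pi$ over a periodic point of $g$ has an int-amplified endomorphism. It is therefore of Fano type \cite{Yos}, and it is expected to be toric, following \cite[Question 4.4]{Fak}. We do not prove this, nor that $\pi$ is locally trivial.

In Section \ref{sec:fol} we attach a foliation to $f$ and show that its general leaf is compact and rationally connected; here we use the method of \cite{Bost,BM,KST}. In Section \ref{sec:fibre} we prove that $f$ expands every divisor class of the generic leaf. In Section \ref{sec:reg} we deduce that the foliation has no singularities, adapting an argument on isosingular loci from \cite{Eph,HM}. The corollaries are proved in Section \ref{sec:cor}.

\begin{notations}\label{not}
We put $n=\dim X$ and $\delta=\deg f$, and write $f^{m*}$ for $(f^m)^*$. The map $f$ is finite and flat. Its ramification divisor $R$ satisfies $K_X\sim f^*K_X+R$. Numerical equivalence is denoted by $\equiv$, and $\NE(X)\subset N_1(X)$ is the closed cone of curves. The operators $f^*$ on $N^1(X)$ and $f_*$ on $N_1(X)$ are invertible and transpose to each other. We have $f^*f_*=\delta$ on $N^1(X)$ and $f_*\NE(X)=\NE(X)$.

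We fix a very ample divisor $H$ and put
\[
H_m=(f^*)^{-m}H=\delta^{-m}f^m_*H .
\]
This is an ample $\Q$-class, and $H_m\cdot f^m_*C=H\cdot C$ for every curve $C$.
\end{notations}

\section{The foliation of a self-map}\label{sec:fol}

The differential of $f$ gives an increasing chain of vector bundles
\[
E_0\subset E_1\subset E_2\subset\cdots,\qquad E_m=f^{m*}T_X .
\]
We are going to isolate the part of $E_m$ whose slopes tend to infinity. Slopes are taken with respect to $H$ unless another class is indicated.

\begin{remark}\label{rem:slopes}
For a torsion-free sheaf $E$, let $\lambda_1(E)\geq\lambda_2(E)\geq\cdots$ be its Harder--Narasimhan slopes, repeated according to the ranks. We recall three facts.
\begin{itemize}
\item[(a)] $\lambda_i(E)$ is the maximum of $\mu_{\min}$ over the subsheaves of rank $\geq i$. Hence $\lambda_i(E)\le\lambda_i(E')$ if $E\subset E'$.
\item[(b)] The Harder--Narasimhan filtration commutes with finite flat pull-back, if the polarization is pulled back too \cite[Lemma 3.2.2]{HL}.
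\item[(c)] If $\Gamma$ is the intersection of $n-1$ general members of $|H|$, then $\mu_{\min}(E|_\Gamma)\ge\mu_{\min}(E)-\mathrm{rk}(E)\,H^n$. This follows from the Grauert--M\"ulich theorem \cite[Theorem 3.1.2]{HL}, applied to the graded pieces of $E$.
\end{itemize}
\end{remark}

\begin{proposition}\label{prop:fol}
There is a foliation $\F\subset T_X$, that is, a saturated subsheaf closed under the Lie bracket, such that
\begin{itemize}
\item[(i)] $df(\F)\subset f^*\F$, and the induced map $T_X/\F\to f^*(T_X/\F)$ is an isomorphism in codimension one;
\item[(ii)] $\mu_{\min}(f^{m*}\F)\to\infty$ as $m\to\infty$, unless $\F=0$.
\end{itemize}
\end{proposition}

\begin{proof}
Each sequence $\lambda_i(E_m)$ is nondecreasing and takes values in $\frac1{n!}\Z$. Let $k$ be the number of unbounded ones. The others are eventually constant, say equal to $\lambda_{k+1}\ge\dots\ge\lambda_n$. If $k=0$, the degree of $E_m$ is eventually constant, so $R=0$ and we take $\F=0$. If $k=n$ we take $\F=T_X$.

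Suppose $0<k<n$, and let $m\geq m_0$ with $m_0$ large. The Harder--Narasimhan filtration of $E_m$ has a term $E_m^+$ of rank $k$. By Remark \ref{rem:slopes} (b), applied to $H\equiv f^{m*}H_m$, we have $E_m^+=f^{m*}\F_m$ for a saturated subsheaf $\F_m\subset T_X$. Put $Q_m=E_m/E_m^+$.

Since $\mu_{\min}(E_m^+)>\lambda_{k+1}=\mu_{\max}(Q_{m+1})$, we have $E_m^+\subset E_{m+1}^+$. The induced map $Q_m\to Q_{m+1}$ is generically an isomorphism between torsion-free sheaves of the same degree. So it is an isomorphism in codimension one. Since $f^m$ is faithfully flat, $df(\F_m)\subset f^*\F_{m+1}$, and $T_X/\F_m\to f^*(T_X/\F_{m+1})$ is an isomorphism in codimension one.

We claim that $\F_m=\F_{m+1}$ for $m\gg0$. Write $H_1^{n-1}=cH^{n-1}+\beta$, where $c>0$ and $\beta$ is a sum of products of ample classes. Choose $a$ such that $E_{m_0}^+(aH)$ is globally generated. Then $E_m^+(aH)$ is generically generated by global sections. Every torsion-free quotient of $E^+_m$ therefore has $\beta$-slope at least $-aH\cdot\beta$. Hence the minimal slope of $E_m^+$ with respect to $H_1$ is at least $c\lambda_k(E_m)-aH\cdot\beta$. As $H\equiv f^*H_1$, it follows that
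\[
\mu_{\min}(f^{(m+1)*}\F_m)=\mu_{\min}(f^*E_m^+)\to\infty .
\]
So for $m\gg0$ the subsheaf $f^{(m+1)*}\F_m\subset E_{m+1}$ maps to zero in $Q_{m+1}$. This gives $\F_m\subset\F_{m+1}$ and proves the claim.

Let $\F$ be the common value. It satisfies (i) and (ii). The bracket induces a linear map $\bigwedge^2\F\to T_X/\F$. Its pull-back $\bigwedge^2E_m^+\to Q_m$ vanishes as soon as $2\lambda_k(E_m)>\lambda_{k+1}$.
\end{proof}

If $\F=0$, then $f$ is \'etale and we take $Y=X$ in Theorem \ref{thm:main}. From now on we suppose that $k=\mathrm{rk}\,\F$ is positive.

\begin{notations}\label{not:S}
Put $\mathcal N=\det(T_X/\F)$, and let $\omega\in H^0(X,\Omega_X^{n-k}\otimes\mathcal N)$ be the twisted form that defines $\F$. Let $I$ be the ideal generated by the coefficients of $\omega$, and let $S$ be its zero set. It has codimension at least two, and it is the set where $\F$ is not a subbundle. By Proposition \ref{prop:fol} (i), there is an isomorphism $f^*\mathcal N\simeq\mathcal N$ under which $f^*\omega=\omega$. Consequently
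\begin{equation}\label{eq:ideal}
I\subset f^{-m}I\cdot\OO_X\qquad\text{for all }m\geq0 .
\end{equation}
We say that a projective variety $V$ mapping to $X$ is \emph{$(m,\varepsilon)$-connected} if any two points of $V$ lie on a connected union of rational curves of $V$ whose total $H_m$-degree is at most $\varepsilon$.
\end{notations}

\begin{lemma}\label{lem:chains}
The foliation $\F$ is algebraically integrable. For every $\varepsilon>0$ and all $m\gg0$, the closure of a general leaf is $(m,\varepsilon)$-connected.
\end{lemma}

\begin{proof}
Fix an integer $s\ge H^n/\varepsilon$. Let $\Gamma$ be a general curve as in Remark \ref{rem:slopes} (c). Its genus $\gamma$ does not depend on $m$. The map $u=f^m|_\Gamma$ takes its values outside $S$, and for $m\gg0$ we have
\begin{equation}\label{eq:positive}
\mu_{\min}(u^*\F)>2\gamma+2s .
\end{equation}
In particular $u^*\F$ is ample. We apply the algebraicity theorem of Bost and Bogomolov--McQuillan, in the form of \cite[\S\S4.1--4.2]{KST}. It says that the leaves through the points of $u(\Gamma)$ are algebraic, and it provides a smooth projective variety $M$ with morphisms $p:M\to\Gamma$ and $h:M\to X$ such that:
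\begin{itemize}
\item $p$ has connected fibres and a section $\tau$, with normal bundle $u^*\F$ and $h\circ\tau=u$;
\item $h$ maps a general fibre $M_t$ onto the closure of the leaf through $u(t)$.
\end{itemize}
As $\Gamma$ varies, the curves $u(\Gamma)$ fill a dense open subset of $X$. So $\F$ is algebraically integrable.

By \eqref{eq:positive}, $H^1(\Gamma,u^*\F(-D))=0$ for every effective divisor $D$ of degree $\le 2s$. So deformations of $\tau$ pass through $2s$ general points of $M$. The space of $2s$-pointed stable maps of genus $\gamma$ and class $[\tau]$ is proper, hence its evaluation map to $M^{2s}$ is surjective.

Choose $s$ distinct fibres of $p$ and two points in each of them, and take a stable map through these $2s$ points. It consists of a section of $p$ and of trees of rational curves contained in fibres. Each of the $s$ pairs is joined by the tree in its fibre. The total $h^*H_m$-degree is $H_m\cdot u_*\Gamma=H^n\le s\varepsilon$, so one of these trees has degree at most $\varepsilon$. It follows that all but at most $s-1$ fibres of $p$ are $(m,\varepsilon)$-connected.

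We have found a Zariski dense set of leaves with $(m,\varepsilon)$-connected closure. This property is closed in flat families of subvarieties of $X$, because connected cycles of bounded degree with rational components form a proper family. The Lemma follows.
\end{proof}

\begin{lemma}\label{lem:S}
We have $f^{-1}(S)=S$. There is $a>0$ such that $H_m\cdot C\ge1/a$ for every $m$ and every irreducible curve $C$ that meets $S$ and is not contained in $S$.
\end{lemma}

\begin{proof}
By \eqref{eq:ideal}, $f^{-1}(S)\subset S$. The decreasing sequence $f^{-m}(S)$ stabilizes, and $f$ is surjective, so $f^{-1}(S)=S$.

Choose $a$ such that $I(aH)$ is globally generated. Let $D$ be an irreducible curve with $f^m_*D=eC$, $e\geq1$. It is not contained in $S$. On the normalization of $D$, the ideal $f^{-m}I$ defines a divisor of degree at least $e$. By \eqref{eq:ideal} the same holds for $I$. Hence $e\le aH\cdot D=ae\,H_m\cdot C$.
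\end{proof}

\begin{corollary}\label{cor:almost}
There are a dense open set $X^0\subset X\setminus S$ and a smooth projective morphism $\pi_0:X^0\to Y^0$ whose fibres are leaves of $\F$. They are rationally connected. For every $\varepsilon>0$ and all $m\gg0$, every geometric fibre of $\pi_0$ is $(m,\varepsilon)$-connected.
\end{corollary}

\begin{proof}
Apply Lemma \ref{lem:chains} with $\varepsilon<1/a$. By Lemma \ref{lem:S}, the closure of a general leaf would be contained in $S$ if it met $S$. So the general leaf is closed, smooth and disjoint from $S$. The family of leaves then gives $\pi_0$. The last assertion follows from Lemma \ref{lem:chains} and the closedness noted in its proof. Finally, a smooth rationally chain connected variety is rationally connected.
\end{proof}

\section{The action on the generic leaf}\label{sec:fibre}

The map $f$ need not have a periodic leaf, so we will work with the geometric generic one. This leads to a slightly larger class of self-maps.

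\begin{notations}
A \emph{twisted self-map} of a variety $G$ is a finite surjective morphism of schemes $\varphi:G\to G$ that covers a field automorphism $\sigma$ of $\C$. It is the composition of a finite morphism of complex varieties $G\to G^\sigma$ and an isomorphism of schemes $G^\sigma\to G$. The latter respects differentials and intersection numbers. So Notations \ref{not} make sense for $(G,\varphi)$, and we use them in this section. The eigenvalues of $\varphi^*$ on $N^1(G)$ are algebraic integers.
\end{notations}

The main result of this section is the following.

\begin{proposition}\label{prop:twisted}
Let $\varphi$ be a twisted self-map of a rationally connected variety $G$. Suppose that no eigenvalue of $\varphi^*$ on $N^1(G)$ is an algebraic unit. Then $\varphi^*$ is diagonalizable over $\C$, and the modulus of each eigenvalue is a root of an integer $\geq2$.
\end{proposition}

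We keep these hypotheses until the end of its proof. They are inherited by the iterates of $\varphi$, and it is enough to prove the conclusion for an iterate. Recall that $G$ has no nonzero holomorphic forms of positive degree, and that numerical and linear equivalence of divisors coincide on $G$.

\begin{lemma}\label{lem:lattice}
Let $V\subset N_1(G)_\Q$ be a $\varphi_*$-stable subspace. Let $D_0,D_1,\dots$ be integral divisors such that $(\varphi^*D_{j+1}-D_j)\cdot V=0$ for all $j$. Then $D_0\cdot V=0$.
\end{lemma}

\begin{proof}
Integral divisors define a lattice $\Lambda$ in the dual of $V$, and $\varphi^*$ acts injectively on it. The image of $D_0$ lies in $\Lambda_\infty=\bigcap_j\varphi^{j*}\Lambda$. Now $\varphi^*$ is an automorphism of $\Lambda_\infty$, so its eigenvalues on $\Lambda_\infty$ are units. Hence $\Lambda_\infty=0$.
\end{proof}

The next argument goes back to Nakayama's treatment of negative curves \cite{Nak}; compare \cite{MZ23}.

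\begin{lemma}\label{lem:rigid}
Let $E$ be a prime divisor such that every effective divisor numerically proportional to $E$ is a multiple of $E$. Then $\varphi^{e*}E$ is a multiple of $E$ for some $e\ge1$.
\end{lemma}

\begin{proof}
Put $E_j=\varphi^j(E)$. Since $\varphi^{j*}\varphi^j_*E\equiv\delta^jE$, we have $\varphi^{-j}(E_j)=E$. Applying $\varphi^j$ to $\varphi^{-j-1}(E_{j+1})=E$ gives $\varphi^{-1}(E_{j+1})=E_j$.

If the $E_j$ were all distinct, then $E_j\not\subset R$ and $\varphi^*E_{j+1}=E_j$ for $j\gg0$. Lemma \ref{lem:lattice} would give $E_j\equiv0$, which is absurd. So $E_j=E_{j+e}$ for some $j\geq 0$ and $e\ge 1$. Taking preimages by $\varphi^{j+e}$ gives $\varphi^{-e}(E)=E$.
\end{proof}

Before running the minimal model program we collect some facts on fibrations, which we describe by their function fields.

\begin{remark}\label{rem:fields}
Let $\K$ be a field with $\C\subset\K\subset\C(G)$, algebraically closed in $\C(G)$, and of transcendence degree $p$ over $\C$. Let $\mathcal C(\K)\subset\Omega_G^1$ be the saturated subsheaf of rank $p$ generically spanned by the $dh$ with $h\in\K$. It determines $\K$. Put $N(\K)=-c_1(\mathcal C(\K))$. A prime divisor is \emph{$\K$-vertical} if its valuation is nontrivial on $\K$.

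Let $\K'$ be a second such field, and suppose that $\K$ contains $\varphi^*\K'$ and is algebraic over it. Then a prime divisor $P$ is $\K$-vertical if and only if $\varphi(P)$ is $\K'$-vertical. The determinant of $\varphi^*\mathcal C(\K')\to\mathcal C(\K)$ vanishes on a divisor $R(\K)$ with
\begin{equation}\label{eq:ram}
\varphi^*N(\K')=N(\K)+R(\K),\qquad 0\le R(\K)\le R .
\end{equation}

\emph{Every component of $R(\K)$ is $\K$-vertical.} Indeed, suppose that $P$ is not $\K$-vertical, and let $h_1,\dots,h_p$ be a transcendence basis of $\K'$. The $h_i$ restrict to algebraically independent functions on $\varphi(P)$, and the $\varphi^*h_i$ do the same on $P$. So their differentials are bases of $\mathcal C(\K')$ and $\mathcal C(\K)$ at the generic points of $\varphi(P)$ and $P$.
\end{remark}

\begin{remark}\label{rem:Kalpha}
Suppose that $\alpha\in N_1(G)$ is nonnegative on all effective divisors. Let $\K(\alpha)$ be the set of rational functions whose polar divisor has degree zero on $\alpha$. It is a subfield, algebraically closed in $\C(G)$. Every $\K(\alpha)$-vertical prime divisor has degree zero on $\alpha$.

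By the projection formula, $\varphi^*\K(\varphi_*\alpha)\subset\K(\alpha)$. This extension is algebraic. Indeed, the coefficients of the characteristic polynomial of $h\in\K(\alpha)$ with respect to $\varphi$ have their poles on the images of the poles of $h$, and $\varphi_*P\cdot\varphi_*\alpha=\delta\,P\cdot\alpha$.
\end{remark}

\begin{remark}\label{rem:mori}
Let $(G,\Delta)$ be a klt pair such that $K_G+\Delta$ is not pseudoeffective. By \cite[Corollary 1.3.3]{BCHM} there are a birational contraction $G\dashrightarrow G'$ onto a $\Q$-factorial variety and a Mori fibre space $\rho:G'\to B$ for the transform of $(G,\Delta)$. A general fibre $\Phi$ of $\rho$, with the induced boundary, is a klt log Fano pair. Hence it is rationally connected \cite{Zha}.

A general complete intersection curve in $\Phi$ lies in the open set where $G'$ and $G$ are isomorphic. We call its class $\alpha\in N_1(G)$ a \emph{Mori class}. It is nonnegative on effective divisors, and
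\[
(K_G+\Delta)\cdot\alpha<0,\qquad \K(\alpha)=\C(B).
\]
Since $\rho$ has relative Picard number one, a divisor of degree zero on $\alpha$ is, on $G'$, $\Q$-linearly equivalent to a pull-back from $B$. So the hyperplane $\alpha^\perp\subset N^1(G)$ is spanned by the $\K(\alpha)$-vertical prime divisors and the prime divisors contracted by $G\dashrightarrow G'$. The latter satisfy the hypothesis of Lemma \ref{lem:rigid}, because a rational function with poles only along them is constant.
\end{remark}

The individual steps of this minimal model program are not assumed to be equivariant. We now show that its outcome is.

\begin{lemma}\label{lem:periodic}
If $\alpha$ is a Mori class, there are integers $e\ge1$ and $q\ge2$ such that $\varphi^e_*\alpha=q\alpha$. In particular $\varphi^{e*}\K(\alpha)\subset\K(\alpha)$.
\end{lemma}

\begin{proof}
For $j\geq 0$ put $\alpha_j=\varphi^j_*\alpha$, $\K_j=\K(\alpha_j)$ and $N_j=N(\K_j)$. All the $\K_j$ have transcendence degree $p=\dim B$. By Remarks \ref{rem:fields} and \ref{rem:Kalpha},
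\[
\varphi^*N_{j+1}=N_j+R_j ,
\]
where each component of $R_j$ is a component $P$ of $R$ with $P\cdot\alpha_j=0$.

For each component $P$ of $R$, the sequence $P\cdot\alpha_j$ is a linear recurrence. By the Skolem--Mahler--Lech theorem \cite{Lech}, there is $e\geq1$ such that, on each residue class modulo $e$, each of these sequences either has finitely many zeros or vanishes eventually. In the second case it vanishes on the whole class, since $\varphi_*$ is invertible. So for $j\gg0$ we have $R_j\cdot\alpha_i=0$ for all $i\geq0$ congruent to $j$ modulo $e$.

Let $V$ be the span of $\alpha_0,\alpha_e,\alpha_{2e},\dots$. If $j$ is large and divisible by $e$, then
\[
\varphi^{e*}N_{j+e}-N_j=\sum_{r=0}^{e-1}\varphi^{r*}R_{j+r}
\]
vanishes on $V$. Lemma \ref{lem:lattice}, applied to $\varphi^e$, gives $N_j\cdot V=0$. We fix one such $j>0$. In particular $N_j\cdot\alpha=0$.

We claim that $\K_j=\K_0$. Let $\Phi$ be a general fibre of $\rho$. Let $U\subset\Phi$ be the open set along which $G'$ is isomorphic to $G$ and $\rho$ is smooth. Its complement has codimension at least two. The line bundle $\mathcal A=\det\mathcal C(\K_j)\subset\Omega^p_G$ has degree zero on $\alpha$, so $\mathcal A|_U$ is torsion.

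The bundle $\Omega^p_G|_U$ has a filtration whose graded pieces are sums of copies of $\Omega^i_U$. The piece with $i=0$ is the subsheaf $\det\mathcal C(\K_0)|_U$. If $\K_j\ne\K_0$, we therefore obtain a nonzero map $\mathcal A|_U\to\Omega^i_U$ with $i\ge1$. The cyclic covering of $U$ that trivializes $\mathcal A$ extends to a covering $\Phi'\to\Phi$, \'etale in codimension one, and $\Phi'$ carries a nonzero reflexive $i$-form. But $\Phi'$ underlies a klt log Fano pair, so it is rationally connected \cite{Zha}. Such a variety has no nonzero reflexive forms of positive degree \cite[Theorem 5.1]{GKKP}. This proves the claim.

It follows that $\varphi^{j*}$ takes $\K_0$-vertical divisors to sums of $\K_0$-vertical divisors. By Remark \ref{rem:mori} and Lemma \ref{lem:rigid}, a power of $\varphi^*$ preserves $\alpha^\perp$. So $\alpha$ is an eigenvector of a power of $\varphi_*$. The eigenvalue is a positive rational algebraic integer, and it is not $1$.
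\end{proof}

To produce enough Mori classes we use the following boundary, which appears in \cite{FG}.

\begin{lemma}\label{lem:klt}
Let $\psi:G_1\to G_2$ be a finite surjective morphism of smooth varieties, with ramification divisor $R_\psi$. Put $\Theta=\frac1{\deg\psi}\psi_*R_\psi$. Then $(G_2,\Theta)$ is klt.
\end{lemma}

\begin{proof}
Let $h=\psi\circ b:\widetilde G\to G_2$ be a Galois closure, with group $\mathfrak G$, and put $b_\gamma=b\circ\gamma$ for $\gamma\in\mathfrak G$. Then $h^*\Theta$ is the average of the divisors $b_\gamma^*R_\psi=R_h-R_{b_\gamma}$. Hence $h^*(K_{G_2}+\Theta)$ is the average of the divisors $K_{\widetilde G}-R_{b_\gamma}=b_\gamma^*K_{G_1}$. Being sub-klt is preserved by averages, and it is invariant under finite crepant pull-back \cite[Proposition 5.20]{KM}.
\end{proof}

\begin{lemma}\label{lem:enough}
There are Mori classes $\alpha_1,\dots,\alpha_r$ with $\K(\alpha_1)\cap\dots\cap\K(\alpha_r)=\C$.
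\end{lemma}

\begin{proof}
Mori classes exist, since $K_G$ is not pseudoeffective. Let $\K$ be the intersection of the fields $\K(\alpha)$ over all Mori classes. Since these fields are algebraically closed in $\C(G)$, finitely many of them already have intersection $\K$. By Lemma \ref{lem:periodic} we may replace $\varphi$ by an iterate and suppose that $\varphi^*\K\subset\K$. This extension is algebraic.

Suppose that $\K$ has transcendence degree $p>0$. If $R(\K)=0$, then $\varphi^*N(\K)=N(\K)$ by \eqref{eq:ram}, so $N(\K)=0$. This gives a nonzero holomorphic $p$-form on $G$, which is impossible. Hence $R(\K)\neq0$. Put
\[
R_m=\sum_{i<m}\varphi^{i*}R,\qquad R'_m=\sum_{i<m}\varphi^{i*}R(\K)\le R_m .
\]
Then $R_m$ is the ramification divisor of $\varphi^m$. We may suppose that $K_G+H$ is ample. The degree of $R'_m$ is at least $m$, so we can choose $m$ such that $K_G+H-R'_m$ is not pseudoeffective.

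Let $A$ be a general effective $\Q$-divisor with small coefficients in the ample class $H_m$, and put
\[
\Delta=\delta^{-m}\varphi^m_*(R_m-R_m')+A .
\]
The pair $(G,\Delta)$ is klt by Lemma \ref{lem:klt}. Since $K_G\equiv\delta^{-m}\varphi^m_*(K_G-R_m)$, we have
\[
K_G+\Delta\equiv\delta^{-m}\varphi^m_*(K_G+H-R'_m),
\]
and this class is not pseudoeffective. Let $\alpha$ be a Mori class for $(G,\Delta)$. From $(K_G+\Delta)\cdot\alpha<0$ we get $\varphi^m_*R'_m\cdot\alpha>0$.

On the other hand, all the components of $\varphi^m_*R'_m$ are $\K$-vertical by Remark \ref{rem:fields}. Since $\K\subset\K(\alpha)$, they have degree zero on $\alpha$. This is a contradiction.
\end{proof}

\begin{remark}\label{rem:kollar}
Consider finitely many proper families of connected $1$-cycles with rational components on $G$. There is a dominant rational map $G\dashrightarrow Q$, proper over an open subset of $Q$, whose general fibres are the equivalence classes for the relation of being joined by a chain of members \cite[IV.4.16]{Kol}. If $Q$ is a point, then $N_1(G)$ is spanned by the irreducible components of the members \cite[IV.3.13.3]{Kol}.
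\end{remark}

We can now prove the Proposition.

\begin{proof}[Proof of Proposition \ref{prop:twisted}]
Take $\alpha_1,\dots,\alpha_r$ as in Lemma \ref{lem:enough}. After replacing $\varphi$ by an iterate, we have $\varphi_*\alpha_i=q_i\alpha_i$ with integers $q_i\geq2$. Say that $\gamma\in\NE(G)$ is \emph{dominated} by $\alpha_i$ if $t\alpha_i-\gamma\in\NE(G)$ for some $t>0$. In that case the classes $q_i^{-j}\varphi^j_*\gamma$, for $j\in\Z$, stay in the compact set $\NE(G)\cap(t\alpha_i-\NE(G))$. So $\gamma$ is a sum of complex eigenvectors of $\varphi_*$ with eigenvalues of modulus $q_i$. It remains to show that dominated classes span $N_1(G)$.

Let $\Phi$ be a general fibre of the Mori fibre space of $\alpha_i$, of dimension $d$. Let $\widetilde\Phi$ be a resolution of $\Phi$ that maps to $G$. Then $\alpha_i$ is the image of $A^{d-1}$ for a nef and big divisor $A$ on $\widetilde\Phi$. Write $A\sim_\Q A'+E$ with $A'$ ample and $E$ effective. The class
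\[
A^{d-1}-A'^{\,d-1}=\sum_{l=0}^{d-2} E\cdot A^l\cdot A'^{\,d-2-l}
\]
lies in $\NE(\widetilde\Phi)$, and $A'^{\,d-1}$ lies in the interior of this cone. So the image in $G$ of any curve of $\widetilde\Phi$ is dominated by $\alpha_i$.

Since $\widetilde\Phi$ is rationally connected, there is an irreducible family of rational curves on $G$, dominated by $\alpha_i$, that joins two general points of a general fibre. All the components of the cycles in the closure of this family are dominated by $\alpha_i$ too. Let $G\dashrightarrow Q$ be the quotient by these $r$ proper families. It is constant on the general fibres of the $r$ Mori fibre spaces, so $\C(Q)\subset\bigcap_i\K(\alpha_i)=\C$. We conclude by Remark \ref{rem:kollar}.
\end{proof}

We return to $X$ and to the fibration $\pi_0:X^0\to Y^0$. By Proposition \ref{prop:fol} (i), $f$ maps a general leaf onto a leaf. So it induces a dominant rational self-map of $Y^0$, that is, an embedding of $\C(Y^0)$ into itself. Extend this embedding to an automorphism $\sigma$ of an algebraic closure of $\C(Y^0)$, and identify that field abstractly with $\C$. The geometric generic fibre $G$ of $\pi_0$ is then a rationally connected variety, and $f$ and $\sigma$ induce a twisted self-map $\varphi$ of $G$. The restriction $N^1(X)\to N^1(G)$ intertwines $f^*$ and $\varphi^*$. In particular the two meanings of $H_m$ agree on $G$.

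\begin{corollary}\label{cor:generic}
The conclusion of Proposition \ref{prop:twisted} holds for the geometric generic fibre $(G,\varphi)$. In particular $H_m|_G\to0$ in $N^1(G)$.
\end{corollary}

\begin{proof}
Write $N_1(G)_\Q=U\oplus U'$, where both summands are $\varphi_*$-stable, the eigenvalues on $U$ are units, and those on $U'$ are not. We have to show that $U=0$.

Let $\mathrm{pr}$ be the projection onto $U$, and let $\Lambda\subset U$ be the image of the lattice of integral $1$-cycles. The operator $\varphi_*$ maps $\Lambda$ into itself with determinant $\pm1$, so it is an automorphism of $\Lambda$. Choose $\varepsilon>0$ so small that the compact set
\[
\{\gamma\in\NE(G)\ :\ H\cdot\gamma\le\varepsilon\}
\]
projects into a ball that meets $\Lambda$ only at $0$.

Let $C$ be a curve of $G$ with $H_m\cdot C\le\varepsilon$ for some $m$. Then $\varphi_*^{-m}C$ belongs to this compact set, and its projection belongs to $\Lambda$. Hence $\mathrm{pr}(C)=0$. By Corollary \ref{cor:almost} and Remark \ref{rem:kollar}, such curves span $N_1(G)$. So $U=0$.
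\end{proof}

\section{Regularity of the foliation}\label{sec:reg}

We are going to show that $S$ is empty. A singular point of $\F$ would produce many other points with the same singularity, and we will count them in two ways.

\begin{proposition}\label{prop:regular}
The foliation $\F$ is a subbundle of $T_X$.
\end{proposition}

\begin{proof}
Suppose that $S\ne\emptyset$. Since $f^{-1}(S)=S$, the map $f$ permutes the components of $S$. After replacing $f$ by an iterate, there is a component $S_0$ with $f^{-1}(S_0)=S_0$.

\emph{Step 1: a point over which all iterates are \'etale.}
Let $(\OO,\m)$ be the local ring of $X$ at the generic point of $S_0$. By flatness and \eqref{eq:ideal},
\[
\mathrm{length}(\OO/I)\cdot\mathrm{length}(\OO/f^*\m\cdot\OO)=\mathrm{length}(\OO/f^*I\cdot\OO)\le\mathrm{length}(\OO/I).
\]
So $f$ is \'etale at the generic point of $S_0$. As $f^{-m}(S_0)=S_0$, the set $S_0$ is not contained in the branch locus of any iterate. We fix a very general point $x\in S_0$. For every $m$, the map $f^m$ is \'etale at all the points of $f^{-m}(f^m(x))$.

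\emph{Step 2: copies of the singularity.}
Let $d$ be the degree of $f$ on a general leaf. Let $W_m\subset X\times X$ be the closure of the set of pairs $(z,z')$ with $z$ general, $z'$ on the leaf through $z$, and $f^m(z)=f^m(z')$. It is a union of components of $X\times_{f^m,X,f^m}X$, and it has degree $d^m$ over the first factor. By Step 1, over an analytic neighbourhood of $x$ it is the disjoint union of the graphs of $d^m$ local biholomorphisms $\psi$. They satisfy $\pi_0\circ\psi=\pi_0$ as meromorphic maps.

Let $\Sigma_m$ be the set of the $d^m$ points $\psi(x)$, and let $Z$ be the Zariski closure of $\bigcup_m\Sigma_m$. Choose points $x_i\in X^0$ converging to $x$. After passing to a subsequence, the leaves through the $x_i$ converge to an effective $k$-cycle $\Lambda$, which is numerically equivalent to a general leaf. Each $\psi(x_i)$ lies on the leaf through $x_i$. Hence $Z\subset\mathrm{Supp}\,\Lambda$.

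\emph{Step 3: $\dim Z\geq k$.}
Let $Z'$ be a component of $Z$ of dimension $j<k$. The set $\Sigma_m$ lies in one fibre of the finite map $f^m$. Cutting by $j$ general hyperplanes through $f^m(x)$, we find
\[
\#(\Sigma_m\cap Z')\le(f^{m*}H)^j\cdot Z' .
\]
For some integer $b$, the variety $Z'$ is a component of a proper intersection of a component of $\Lambda$ with $k-j$ members of $|bH|$. Let $L$ be a general leaf. Using $H\equiv f^{m*}H_m$ and $f^m_*L\equiv d^mL$, we get
\[
(f^{m*}H)^j\cdot Z'\le b^{k-j}(f^{m*}H)^j\cdot H^{k-j}\cdot L=b^{k-j}d^m\,(H^j\cdot H_m^{k-j}\cdot L).
\]
By Corollary \ref{cor:generic} the right-hand side is $o(d^m)$. Since $\#\Sigma_m=d^m$, some component of $Z$ has dimension at least $k$.

\emph{Step 4: vector fields.}
Embed $Y^0$ in a projective space. Then $\pi_0$ is given by a tuple $s=(s_0,\dots,s_N)$ of sections of a line bundle on $X$ with no common divisor. In local trivializations we regard $s$ as a tuple of functions. Since local rings are factorial, for each $\psi$ as above $s\circ\psi$ is the product of $s$ and a unit.

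Fix $r\geq1$. The algebraic group of $r$-jets of coordinate changes and of units acts on the space of $r$-jets of tuples. Let $Z_r\subset X$ be the set of points at which the $r$-jet of $s$ lies in the orbit of its $r$-jet at $x$. It is locally closed and it contains every $\Sigma_m$. So it has a smooth point $z$ at which its dimension is at least $k$.

Choose local coordinates at $z$. For $v\in T_zZ_r$, let $\partial_v$ be the corresponding constant vector field. The $r$-jet of $\partial_vs$ at $z$ is tangent to the orbit. This means that
\[
\partial_v s\equiv\xi(s)+us\mod\m_z^{r+1}
\]
for a function $u$ and a vector field $\xi$ that vanishes at $z$. The field $\partial_v-\xi$ has value $v$ at $z$. Now transport these fields to $x$ by a coordinate change that matches the $r$-jets of $s$ at $x$ and at $z$, up to a unit. We obtain germs of vector fields $\eta_1,\dots,\eta_k$ at $x$, with linearly independent values, and germs of functions $u_1,\dots,u_k$, such that
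\begin{equation}\label{eq:approx}
\eta_i(s)-u_is\equiv0\mod\m_x^r .
\end{equation}

Consider the linear map of modules over the analytic local ring
\[
\Theta:T_{X,x}\oplus\OO_{X,x}\to\OO_{X,x}^{N+1},\qquad(\eta,u)\mapsto\eta(s)-us .
\]
By the Artin--Rees lemma, for $r$ large we have $\mathrm{Im}\,\Theta\cap\m_x^r\OO_{X,x}^{N+1}\subset\m_x\mathrm{Im}\,\Theta$. For such an $r$ we can modify the $\eta_i$ and the $u_i$, without changing their values at $x$, so that \eqref{eq:approx} becomes an equality. The $\eta_i$ are then tangent to the fibres of $\pi_0$. Since $\F$ is saturated, they are sections of $\F$. They are independent at $x$, so $\F$ is a subbundle at $x$. This contradicts $x\in S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A regular foliation with a compact rationally connected leaf on a projective manifold is the relative tangent bundle of a smooth morphism with connected fibres onto a projective manifold \cite[Corollary 2.11]{Hor}. So $\F=T_{X/Y}$ for such a morphism $\pi:X\to Y$. All its fibres are rationally connected, because this property is invariant under smooth deformation.

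The map $f$ sends leaves to leaves, hence it descends to a surjective endomorphism $g$ of $Y$. The map $T_X/\F\to f^*(T_X/\F)$ is the pull-back of $dg$. By Proposition \ref{prop:fol} (i), $g$ is \'etale.

Since $\pi$ is smooth, a divisor that is numerically trivial on $G$ is numerically trivial on every fibre. So $N^1(X/Y)$ is a $\varphi^*$-stable subspace of $N^1(G)$, and the statement on eigenvalues follows from Corollary \ref{cor:generic}. The series $\sum_{m\ge1}H_m$ therefore converges in $N^1(X/Y)$. Its sum is the rational class $(f^*-1)^{-1}H$, and it is $\pi$-ample. Taking a multiple and adding the pull-back of a sufficiently ample divisor of $Y$, we obtain $L$ as in (iii).

For uniqueness, let $\pi$ be any morphism with the stated properties. We claim that a rational curve $C\subset X$ is contracted by $\pi$ if and only if $H_m\cdot C\to0$. By (ii), this determines the fibres of $\pi$.

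By (iii), $f^*L-(1+c)L$ is $\pi$-ample for some $c>0$. If $C$ is contracted, then $L\cdot f_*^{-m}C\le(1+c)^{-m}L\cdot C$, and so $H_m\cdot C\to0$. Suppose instead that $C'=\pi(C)$ is a curve. Choose an ample divisor $A$ on $Y$ and $c'>0$ with $H-c'\pi^*A$ ample. The normalization $\PP^1\to C'$ lifts through the \'etale map $g^m$, so $(g^*)^{-m}A\cdot C'\geq1$. Hence $H_m\cdot C\ge c'$ for all $m$.
\end{proof}

\begin{examples}\label{ex}
Let $g$ be an \'etale endomorphism of $Y$, and let $\mathcal L$ be a line bundle with $g^*\mathcal L\simeq\mathcal L^q$ for some $q\geq2$. Raising both coordinates to the $q$-th power gives a morphism
\[
X=\PP(\OO\oplus\mathcal L)\to\PP(\OO\oplus\mathcal L^q)\simeq X\times_{Y,g}Y\to X .
\]
This is a ramified self-map, and its fibration $\pi$ is the bundle projection. For $Y$ a curve, $g$ an automorphism and $\mathcal L$ a torsion bundle, these maps appear in \cite{RS}.

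If $Y$ is an abelian variety, $g$ is multiplication by $2$, $\mathcal L$ is ample and symmetric, and $q=4$, then no finite base change trivializes $\pi$.

In this last example, take $Y$ to be an elliptic curve and contract the negative section. We obtain a ramified self-map of a cone over $Y$. The cone is normal, has Picard number one and is not rationally connected. So Theorem \ref{thm:main} fails for it.
\end{examples}

\section{Primitive self-maps and Euler characteristics}\label{sec:cor}

It remains to derive the two consequences stated in the Introduction.

\begin{proof}[Proof of Corollary \ref{cor:primitive}]
Since $f$ is primitive, either $Y$ is a point or $Y=X$.

If $Y$ is a point, then $X$ is rationally connected and Section \ref{sec:fibre} applies to $(G,\varphi)=(X,f)$. Let $\alpha$ be a Mori class. By Lemma \ref{lem:periodic} an iterate of $f$ preserves $\K(\alpha)$, so $\K(\alpha)=\C$. The proof of Proposition \ref{prop:twisted}, with $r=1$, shows that an iterate of $f^*$ is diagonalizable with all its eigenvalues of the same modulus $q\geq2$. Such a map is polarized \cite[Propositions 1.1 and 2.9]{MZ18}.

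Suppose that $Y=X$, so that $f$ is \'etale. We use the following facts from \cite{Cam}. The core fibration is functorial for dominant maps. Its base is a point exactly when the variety is special, and has full dimension exactly when the variety is of general type. Finite \'etale coverings of special varieties are special, and their Albanese maps are surjective with connected fibres.

Since $\deg f\geq2$, the variety $X$ is not of general type. By primitivity it is special. The main theorem of \cite{OAI} says that the fundamental group of a special compact K\"ahler manifold is virtually abelian. So there is a homomorphism from $\pi_1(X)$ to a finite group whose kernel is free abelian. Intersect the kernels of all the homomorphisms from $\pi_1(X)$ to this finite group. The result is a free abelian normal subgroup of finite index, stable under every endomorphism of $\pi_1(X)$.

Let $X'\to X$ be the corresponding Galois covering, with group $\mathfrak G$, and let $a:X'\to A$ be the Albanese map. It induces an isomorphism of fundamental groups. The map $f$ lifts to an \'etale self-map $f'$ of $X'$, which induces a self-map $h$ of $A$. Both $\deg f'$ and $\deg h$ equal the index of $f'_*\pi_1(X')$ in $\pi_1(X')$. So $\dim A>0$, and $f'$ is the base change of $h$ by $a$. Since $f$ descends along $X\to A/\mathfrak G$, primitivity gives $\dim A=n$. Hence $a$ is birational.

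Let $T\subsetneq A$ be the closed set over which $a$ is not an isomorphism, and suppose that $T\neq\emptyset$. It is $\mathfrak G$-stable and $h^{-1}(T)=T$. So $T$ is invariant under translation by the kernel of the linear part of $h^m$, for every $m$. These kernels have unbounded order. Therefore the identity component $B$ of the group of translations preserving $T$ satisfies $0<\dim B<n$. It is stable under the linear parts of $h$ and of the elements of $\mathfrak G$. Then $f$ descends along $X\to(A/B)/\mathfrak G$, contrary to primitivity. So $T=\emptyset$ and $X'\simeq A$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:euler}]
Since $\pi$ is smooth with rationally connected fibres, $\chi(\OO_X)=\chi(\OO_Y)$, $\pi_1(X)\simeq\pi_1(Y)$, and $e(X)$ is a multiple of $e(Y)$. The map $g$ is \'etale. So
\[
\chi(\OO_Y)=\deg g\cdot\chi(\OO_Y),\qquad e(Y)=\deg g\cdot e(Y),
\]
and $\pi_1(Y)$ is isomorphic to a subgroup of itself of index $\deg g$. Each of the three hypotheses forces $\deg g=1$. If moreover $\deg f\ge2$, then $Y\neq X$.
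\end{proof}

\end{document}
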